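\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\rr{\mathbb R}
\def\cc{\mathbb C}
\def\zz{\mathbb Z}
\def\var{\varepsilon}
\def\im{\operatorname{Im}}
\def\mck{\mathcal K}
\def\mcs{\mathcal S}
\def\mcc{\mathcal C}
\title{On outer billiards integrable near the table\\ and near infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The outer billiard about a closed convex planar curve is an area-preserving map of its exterior. For an ellipse the exterior is foliated by invariant curves. M.~Bialy proved that no other curve has such a foliation of the whole exterior. In the present paper we show that only the two ends of the exterior matter: {\it if a $C^\infty$-smooth curve of positive curvature has an exterior neighborhood and a neighborhood of infinity, however small, that are filled by invariant curves, then it is an ellipse.} No symmetry, algebraicity or closeness to an ellipse is assumed. Consequently, every other such outer billiard has infinitely many zones of instability. The proof compares two complex parameters on the curve, one supplied by each end. S.~Tabachnikov's conjecture, in which only the neighborhood of the curve is assumed to be foliated, remains open.
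\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $\gamma\subset\rr^2$ be an {\it oval}, that is, a $C^\infty$-smooth simple closed curve of positive curvature, oriented counterclockwise. The {\it outer billiard map} $T$ acts on its exterior. A point $A$ is sent to the point $T(A)$ such that the segment from $A$ to $T(A)$ touches $\gamma$ at its midpoint and agrees there with the orientation of $\gamma$. By an {\it invariant curve} we mean a $T$-invariant simple closed curve surrounding $\gamma$. KAM theory provides invariant curves arbitrarily close to $\gamma$ and arbitrarily far from it \cite{moser, douady, amiran}, in general with gaps between them. For an ellipse there are no gaps, since all the larger concentric homothetic ellipses are invariant.

For ordinary billiards, the Birkhoff Conjecture asserts that absence of gaps characterizes ellipses. H.~Poritsky proved it under an additional assumption on nested caustics \cite{poritsky}. Later it was proved for foliations of the whole phase cylinder \cite{bialy93}, for tables close to ellipses \cite{adk, ks}, and for centrally symmetric tables foliated up to rotation number $\frac14$ \cite{bm}. Recent preprints of OpenAI \cite{o1, o2} prove it for Euclidean billiards foliated near the boundary.

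The analogous conjecture for outer billiards is due to S.~Tabachnikov \cite{tab}: if an exterior neighborhood of $\gamma$ is foliated by invariant curves, then $\gamma$ is an ellipse. Its polynomial version was proved by Tabachnikov \cite{tab} under a non-degeneracy assumption, and by A.~Glutsyuk and E.~Shustin \cite{gs} in general. Glutsyuk \cite{gl} obtained the outer counterpart of Poritsky's theorem: a curve with area Poritsky property is a conic. The result closest to ours is the theorem of M.~Bialy \cite{bialy}, proved by a method of Hopf type: if the {\it whole} exterior is foliated by invariant curves, then $\gamma$ is an ellipse.

In the present paper we reach the same conclusion without any assumption on the dynamics in an arbitrarily large compact part of the exterior (Subsection 1.1, Section 6). On the way we show that integrability near the table alone makes the curve analytic and strongly restricts its complex singularities (Subsection 1.2, Sections 3--5). Section 2 contains background material.

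\subsection{Integrability at the two ends of the phase cylinder}

\begin{definition}
An outer billiard is {\it integrable near the table}, if every exterior point close enough to $\gamma$ lies on an invariant curve. It is {\it integrable near infinity}, if every point far enough from $\gamma$ lies on an invariant curve.
\end{definition}

No regularity is required of these curves or of the family they form.

\begin{theorem}\label{main}
If the outer billiard about an oval is integrable near the table and near infinity, then the oval is an ellipse.
\end{theorem}

The union of all the invariant curves is closed in the exterior \cite{herman}. Let us call the components of its complement {\it zones of instability}. Each zone lies between two KAM curves, so finitely many zones are contained in a compact subset of the exterior. This gives the following corollary.

\begin{corollary}
The outer billiard about every non-elliptic oval has infinitely many zones of instability.
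\end{corollary}

\begin{remark}
The two ends of the phase cylinder of an ordinary billiard are exchanged by time reversal, so integrability near one end is the same as integrability near both. For an outer billiard the two ends are different. Theorem \ref{main} settles the two-ended form of the problem. It does not settle Tabachnikov's conjecture, which is the one-ended form.
\end{remark}

\subsection{Analyticity and complex singularities}

Let $[\cdot,\cdot]$ be the determinant of two vectors. Let $x$ be the affine length parameter of $\gamma$, so that $[\gamma',\gamma'']=1$, and let $\ell$ be its period.

\begin{theorem}\label{tan}
Let the outer billiard be integrable near the table. Then $\gamma$ is analytic. There exists a real-analytic map $P(\theta,h)$, defined for $\theta\in\rr/\ell\zz$ and small $h$ and even in $h$, such that
\begin{equation}\label{conj}
P(\theta,0)=\gamma(\theta),\qquad T(P(\theta,h))=P(\theta+h,h)\quad\text{for } h>0.
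\end{equation}
The pair $(\theta,h^2)$ is an analytic coordinate system near $\gamma$.
\end{theorem}

\begin{theorem}\label{tstrip}
Let the outer billiard be integrable near the table. Then $\gamma(x)$ extends meromorphically to a strip $\mcs=\{|\im x|<H\}$, $0<H\leq\infty$, and does not extend meromorphically across any point of $\partial\mcs$.
\end{theorem}

Theorem \ref{tstrip} is used as follows. The dynamics near infinity is governed by another parameter $\sigma$ on $\gamma$ and by the function $K=(dx/d\sigma)^{3/2}$. By Theorem \ref{tstrip}, the continuation of $K$ has no zeros. A rescaling argument then bounds $K$ by $Cd^{-3/2}$, where $d$ is the distance to the boundary of its strip of analyticity. The scale-invariant growth for the dynamics near infinity is $d^{-2}$. So this dynamics stays perturbative up to the boundary of the strip, and integrability continues $K$ across it. Finally $K$ is entire and bounded, and $\gamma$ is an ellipse.

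Sections 3--5 adapt to outer billiards several ideas that were introduced in \cite{o1, o2} for ordinary billiards. These are: deducing analyticity from one Fourier coefficient of the action of each period (Lemma \ref{lrow} is modeled on \cite[Section 2]{o1}; the Fourier test itself is used in \cite{adk}); a Newton scheme with division at resonances; algebraic dependence of a finite orbit on its ends, proved by letting the reflections coalesce; and the principle that one regular point allows one to cross a whole boundary line. We use no statement from those papers and prove everything needed. Their analysis of a natural boundary is replaced here by the argument at infinity in Section 6.

\section{Background material}

We describe $T$ by its action on tangent segments that touch $\gamma$ at their midpoints: a segment is sent to the one that starts where it ends. This is an area-preserving twist map \cite{boyland}. By Birkhoff's theorem \cite{herman}, each invariant curve is a graph over the tangency point. Below $c$ and $C$ denote positive constants that may change from line to line.

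\subsection{Coordinates near the table}

One has $\gamma'''=-k\gamma'$, where $k=[\gamma'',\gamma''']$ is the affine curvature. Let $(x,t)$ denote the segment from $\gamma(x)-t\gamma'(x)$ to $\gamma(x)+t\gamma'(x)$. The invariant area form is $t\,dx\wedge dt$. Set $S(x,x')=[\gamma'(x),\gamma'(x')]$. Successive segments satisfy $\gamma(x_1)-\gamma(x_0)=t_0\gamma'(x_0)+t_1\gamma'(x_1)$, that is,
\begin{equation}\label{t01}
t_0=\frac{\int_{x_0}^{x_1}S(x,x_1)\,dx}{S(x_0,x_1)},\qquad
t_1=\frac{\int_{x_0}^{x_1}S(x_0,x)\,dx}{S(x_0,x_1)}.
\end{equation}
The area between the curve and the two tangent lines is a generating function:
$$L(x_0,x_1)=\frac{t_0t_1}2S(x_0,x_1)-\frac12\iint_{x_0<x<x'<x_1}S,\qquad dL=\frac{t_1^2dx_1-t_0^2dx_0}2.$$
The function $S$ is determined by $k$:
$$S(x,x')=x'-x-\int_x^{x'}(x'-y)k(y)S(x,y)\,dy.$$
Therefore these formulas make sense for an arbitrary periodic function $k$, and in the complex domain if $k$ is holomorphic. With $\tau=x_1-x_0$ they give
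\begin{equation}\label{texp}
t_i=\frac\tau2+\frac{k(x_i)}{24}\tau^3+O(\tau^4),\qquad i=0,1.
\end{equation}
They also give the derivative of $L$ with respect to $k$ in a direction $v$:
\begin{equation}\label{dl}
\tau^5\int_0^1\Big(\frac{s^2(1-s)^2}8+O(\tau^2)\Big)v(x_0+s\tau)\,ds.
\end{equation}
By (\ref{texp}), in the coordinates $(x,\delta)$, $\delta=2t$, the map $T$ has the form
\begin{equation}\label{form}
(x,\delta)\mapsto(x+\delta+O(\delta^3),\ \delta+O(\delta^4)).
\end{equation}
It extends to small $\delta\leq0$, and reversal of segments, $\delta\mapsto-\delta$, conjugates it to its inverse.

\subsection{Coordinates near infinity}

For $g\in\gamma$ let $g^*\in\gamma$ be the other point with a parallel tangent line. Let $e$ be the tangent vector at $g$ normalized by $[g-g^*,e]=1$. Define the parameter $\sigma$ by $[e,de/d\sigma]=1$, and write $g(\sigma)=\gamma(x(\sigma))$. Let $2\omega$ be the period of $\sigma$. Then $g^*(\sigma)=g(\sigma+\omega)$ and $e(\sigma+\omega)=-e(\sigma)$. Define $K>0$ by $g'=Ke$, and set $K^*(\sigma)=K(\sigma+\omega)$. Differentiating the normalization we get
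\begin{equation}\label{ode}
e'=g^*-g,\qquad e''=-(K+K^*)e,\qquad g'=Ke,\qquad x'(\sigma)=K^{2/3}.
\end{equation}
Thus $e$ and $g$ continue holomorphically to every horizontal strip to which $K$ does. If $K$ is constant, then $\gamma$ is an ellipse.

Let $(\sigma,\delta)$ denote the segment from $g+e/\delta$ to $g-e/\delta$. The sign of $\delta$ again records its orientation. The area form is $\delta^{-3}d\sigma\wedge d\delta$. Write the segment following $(\sigma_0,\delta_0)$ as $(\sigma_1+\omega,\delta_1)$, and the next one as $(\sigma_2,\delta_2)$. Then
$$g(\sigma_0)-g^*(\sigma_1)=e(\sigma_0)/\delta_0-e(\sigma_1)/\delta_1.$$
Set $E(\sigma,\sigma')=[e(\sigma),e(\sigma')]$. Taking determinants with $e(\sigma_1)$ and $e(\sigma_0)$ yields
\begin{equation}\label{d01}
\delta_0=\frac{E(\sigma_0,\sigma_1)}{1-\int_{\sigma_0}^{\sigma_1}K(\sigma)E(\sigma,\sigma_1)d\sigma},\qquad
\delta_1=\frac{E(\sigma_0,\sigma_1)}{1-\int_{\sigma_0}^{\sigma_1}K^*(\sigma)E(\sigma_0,\sigma)d\sigma}.
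\end{equation}

\begin{proposition}\label{pstep}
Let $K$ and $K^*$ be holomorphic and bounded by $M$ in the disk of radius $d$ centered at $\sigma_0$, and let $Md^2\leq M_0$. For $|\delta_0|\leq cd$ the two steps depend holomorphically on $(\sigma_0,\delta_0)$, and
$$\frac{\sigma_1-\sigma_0}{\delta_0},\ \frac{\sigma_2-\sigma_1}{\delta_0},\ \frac{\delta_1}{\delta_0}=1+O(M|\delta_0|^2),\qquad
\frac{\delta_2}{\delta_0}=1+O(M|\delta_0|^3/d).$$
The constants depend only on $M_0$. The same holds for backward steps.
\end{proposition}

\begin{proof}
One has $E(\sigma,\sigma+\tau)=\tau(1+O(M|\tau|^2))$. So Rouch\'e's theorem solves the first equation (\ref{d01}) for $\sigma_1$, with the stated estimate. Near $\sigma_0$ the derivatives of $K$ and $K^*$ are $O(M/d)$. Hence
$$\delta_1/\delta_0=1+\tfrac12\delta_0^2(K^*-K)(\sigma_0)+O(M|\delta_0|^3/d).$$
In the second step $K$ and $K^*$ exchange roles, and the quadratic terms cancel. Backward steps are obtained by reversing segments.
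\end{proof}

In particular, for analytic $\gamma$ the map $T^2$ has the form (\ref{form}) in the coordinates $(\sigma,2\delta)$.

\subsection{Two theorems of Hartogs and Levi}

We use the following classical facts, see \cite{siu}.

\smallskip
(H1) Let $V\subset\cc$ be a domain, and let $V'\subset V$ be a disk. A function holomorphic on $(V\times\{r<|\lambda|<1\})\cup(V'\times\{|\lambda|<1\})$ extends holomorphically to $V\times\{|\lambda|<1\}$.

\smallskip
(H2) Let $f(\theta,h)$ be periodic in $\theta$ and holomorphic near $\rr\times\{|h|<\rho\}$. Let $Y(h)$ be the supremum of those $y$ for which $f$ extends holomorphically to a neighborhood of $\{0\leq\im\theta\leq y\}\times\{h\}$ in $\cc^2$. Then $Y$ is superharmonic or identically $+\infty$. The same holds with ``meromorphically'' in place of ``holomorphically''.

\smallskip
Statement (H2) expresses pseudoconvexity of domains of holomorphy and of meromorphy. We apply it to vector functions too, taking the minimum over components.

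\section{Analyticity. Proof of Theorem \ref{tan}}

\subsection{Analyticity of the curve}

Let $\hat v(n)$ be the Fourier coefficient of $v$ at $e^{2\pi inx/\ell}$. Set
$$\Pi_\beta=\{2\pi|\im x|\leq\beta\ell\},\qquad\|v\|_\beta^2=\sum_ne^{2\beta|n|}|\hat v(n)|^2.$$
In this subsection $k$ and $v$ denote arbitrary $\ell$-periodic functions that are real on $\rr$. On $\Pi_\beta$ with $\beta>0$ they are supposed to be holomorphic. Let $W_q(x)$ be the critical value of $\sum_{j<q}L(x_j,x_{j+1})$ on the nearly equidistant chain from $x_0=x$ to $x_q=x+\ell$ constructed in the next proof.

\begin{lemma}\label{lrow}
There is a constant $c_0\neq0$ such that the functionals $\mcc_q(k)=c_0q^4\widehat W_q(q)$ have the following property. Let $0\leq\beta\leq2$, and let $k$ and its derivatives up to order four be bounded by $M$ on $\Pi_\beta$. Then for $q\geq q_0(M)$
\begin{equation}\label{row}
|d\mcc_q(k)v-\hat v(q)|\leq C(M)\,q^{-1}e^{-\beta q}\|v\|_\beta.
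\end{equation}
\end{lemma}

\begin{proof}
Set $h=\ell/q$, $x_j=x+jh+w_j(x)$, $w_0=w_q=0$, $\tau_j=x_{j+1}-x_j$. Criticality means that the two values of $t$ at each interior $x_j$ agree. By (\ref{texp}) this takes the form
$$w_{j+1}-2w_j+w_{j-1}=h^4G(x_j,\tau_{j-1}/h,\tau_j/h,h),$$
where $G$ and its derivatives up to order two in the first three arguments are bounded in terms of $M$. Consider the ball
$$\max_j\big(h^{-2}\|w_j\|_{C^1}+h^{-3}\|w_{j+1}-w_j\|_{C^1}\big)\leq C_1$$
of periodic holomorphic functions on $\Pi_{\beta(1-C_1h^2)}$ that are real on $\rr$; for $\beta=0$ take $C^1$-functions on $\rr$. Reality gives $|\im x_j|\leq(1+C_1h^2)|\im x|$, so the whole chain lies in $\Pi_\beta$. The inverse of the second difference has norm $O(h^{-4})$ from $C^1$ to the above norm. The right-hand side has size $O(h^4)$ and Lipschitz constant $O(h^6)$. So for large $C_1$, and then large $q$, we get a contraction of the ball. Its fixed point is the required chain.

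By criticality and (\ref{dl}), the derivative of $W_q$ in the direction $v$ equals
$$h^5\sum_j\int_0^1\Big(\frac{s^2(1-s)^2}8+O(h^2)\Big)v(x_j+s\tau_j)\,ds.$$
For fixed $j$ and $s$ take $X=x_j+s\tau_j$ as the integration variable in the $q$-th Fourier coefficient. One has $X=x+(j+s)h+O(h^2)$ in $C^1$. By reality, the inverse change is defined on $\Pi_{\beta(1-Ch^2)}$, and
$$e^{-2\pi iqx/\ell}=e^{-2\pi iqX/\ell}(e^{2\pi is}+O(h)).$$
Since $\int_0^1s^2(1-s)^2e^{2\pi is}ds=-24/(2\pi)^4\neq0$, a suitable $c_0$ makes $d\mcc_q(k)v$ the $q$-th Fourier coefficient of $(1+b)v$, where $b$ is holomorphic and $O(1/q)$ on the latter strip. Shift the integral of $bv$ to the lower boundary of this strip. This gives (\ref{row}).
\end{proof}

Now let $k$ be the affine curvature of an oval that is integrable near the table. For large $q$ the chain in Lemma \ref{lrow} is an orbit lying on an invariant graph. So $x_q=x_0+\ell$ implies $t_q=t_0$. Hence $W_q'=0$ and $\mcc_q(k)=0$. Also $\mcc_q(0)=0$.

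Set $M_0=\sup_n(1+|n|)^{16}|\hat k(n)|$. We prove by induction that for some $\beta>0$
\begin{equation}\label{ind}
|\hat k(n)|\leq2M_0(1+|n|)^{-16}e^{-\beta|n|}.
\end{equation}
The constants $C$ below depend only on $M_0$ and $\ell$. Fix a large $B$. Since $\hat k(n)=O(|n|^{-17})$, inequality (\ref{ind}) holds for $|n|\leq B/\beta$ whenever $\beta$ is small enough. Let $N>B/\beta$, and let it hold for $|n|<N$. Let $k_1$ and $k_2$ be the Fourier sums of $k$ over $|n|\leq N/2$ and over $|n|<N$ respectively.

For $0\leq n\leq N/2$ one has $20n\log N/N\leq10\log(1+n)+C$. So $k_1$ is bounded in $C^4$ on the wider strip $\Pi_{\beta+20\log N/N}$. The function $k_2$ is bounded in $C^4$ on $\Pi_\beta$, and $\|k_2-k_1\|_\beta\leq CN^{-31/2}$. Integrate (\ref{row}) from $0$ to $k_1$ on the wider strip, and from $k_1$ to $k_2$ on $\Pi_\beta$. For $q\geq N$ this gives
$$|\mcc_q(k_2)|\leq Ce^{-\beta q}\big(N^{-20q/N}+q^{-1}N^{-31/2}\big).$$
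Integrating (\ref{row}) from $k_2$ to $k$ on the real line gives
$$|\hat k(q)|\leq|\mcc_q(k_2)|+Cq^{-1}\|k-k_2\|_0,\qquad q\geq N.$$
Take $\ell^2$-norms over $q\geq N$. The last term is absorbed, since $N$ is large. We get
$$|\hat k(N)|\leq\|k-k_2\|_0\leq C(N^{-3}+B^{-1/2})N^{-16}e^{-\beta N}.$$
For large $B$ this proves (\ref{ind}) for $|n|=N$. Thus $k$ and $\gamma$ are analytic.

\subsection{Analytic conjugacy to a family of rotations}

The next proposition will be applied at both ends, with $m=1$ and with $m=-3$.

\begin{proposition}\label{pconj}
Let $F$ be a real-analytic map of the form (\ref{form}), periodic in $x$ and preserving the form $\Omega=\delta^mdx\wedge d\delta$, $m\in\{1,-3\}$. Let every real point with small $\delta\neq0$ lie on an invariant graph over the $x$-circle. Then there are analytic coordinates $\theta=x+O(\delta)$, $h=\delta+O(\delta^2)$ in which $F(\theta,h)=(\theta+h,h)$.
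\end{proposition}

\begin{proof}
Normalize the period to $2\pi$. The map $F$ is the time-one map of a formal vector field $(\delta+O(\delta^3))\partial_x+O(\delta^4)\partial_\delta$ preserving $\Omega$. Its contraction with $\Omega$ is closed, and the coefficient at $dx$ vanishes for $\delta=0$. So the field has a formal Hamiltonian, periodic in $x$, with a possible term $\text{const}\cdot\log\delta$. Truncate this Hamiltonian. The orbits of the resulting analytic field are circles; use their frequency $h$ and angle $\theta$ as coordinates. For any given $N$ we thus get $\Omega=a(h)d\theta\wedge dh$ and $F=(\theta+h,h)+O(h^N)$ on a strip $|\im\theta|<2b$.

Fix a small $\rho$. For $0\leq s\leq\rho/4$ set
$$A_s=\{\rho/2-s<|h|<2\rho+s\},\qquad D_s=\{h\in A_s,\ |\im\theta|+\tfrac12|\im h|<b+s\}.$$
Write $F=U\circ\Phi\circ U$, where $U(\theta,h)=(\theta+h/2,h)$.

\medskip
{\bf Claim.} {\it Let $|\Phi-\mathrm{id}|\leq\var$ on $D_s$, let $0<\kappa<s$, and let $\var\leq\kappa^{C_0}$ with $C_0$ large enough. Then a real change of variables, $\var^{1/2}$-close to the identity for $|\im\theta|<b+s-\kappa$, $h\in A_{s-\kappa}$, gives $|\Phi-\mathrm{id}|\leq\var^{3/2}$ on $D_{s-\kappa}$. The density of $\Omega$ remains independent of $\theta$.}

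\medskip
In the proof of the claim, $\lesssim$ and $O$ allow for fixed powers of $\kappa^{-1}|\log\var|$, and each estimate may decrease $s$ by $\kappa/20$. The flux of $\Phi$ vanishes, because $F$ has invariant curves. So up to $O(\var^2)$ the difference $\Phi-\mathrm{id}$ is the Hamiltonian field of a function $R=\sum R_n(h)e^{in\theta}$, and
$$|R_n(h)|\lesssim\var e^{-|n|(b+s-|\im h|/2)},\qquad n\neq0.$$
Only the derivative of $R_0$ is used, so it may be multivalued. The modes $|n|>\kappa^{-2}|\log\var|$ contribute $O(\var^2)$, and we drop them.

Let $n>0$ be one of the remaining indices, and let $h_*\in A_s$ be a zero of $\sin(nh/2)$. Regard $x$ as a function of the current coordinates; its derivative in $\theta$ is close to $1$. For $|\im\theta|<b+s$ the equation $x(F^n(\theta,h))=x(\theta,h)+nh_*$ has a holomorphic solution $h(\theta)=h_*+O(\var)$, real for real $\theta$. For real $\theta$ the orbit lies on an invariant graph over $x$, so it closes up. Hence it closes up for all $\theta$. Adding the increments of $h$ along it gives
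$$\sum_{j<n}R_\theta(\theta+jh_*,h_*)=O(\var^2),\qquad\text{hence}\qquad|R_{\pm n}(h_*)|\lesssim\var^2e^{-n(b+s)}.$$

For $n\neq0$ let $\chi_n$ be the Cauchy integral of $R_n/(2i\sin(nh/2))$ over two circles close to $\partial A_s$. Choose them at distance at least $c\min(\kappa,1/|n|)$ from the zeros of the sine. On them $|\sin(nh/2)|\geq c\kappa e^{|n\im h|/2}$. Therefore $|\chi_n|\lesssim\var e^{-|n|(b+s)}$. By the residue theorem,
$$\Big|R_n-2i\chi_n\sin\frac{nh}2\Big|\leq\sum_{h_*}|R_n(h_*)|\,\Big|\frac{2\sin(nh/2)}{n(h-h_*)}\Big|\lesssim\var^2e^{-|n|(b+s-|\im h|/2)}.$$
So $\chi=\sum\chi_ne^{in\theta}$ is $O(\var)$ on the straight strip $|\im\theta|<b+s$, and
$$\chi\circ U-\chi\circ U^{-1}=R-R_0+O(\var^2)\quad\text{on }D_s.$$
The maps $U^{\pm1}$ send $D_s$ into this strip. Conjugation by the time-one Hamiltonian map of $\chi$ therefore turns $\Phi$ into $(\theta+r(h),h)+O(\var^2)$ with $r=O(\var)$. Take $h+r(h)$ as the new $h$. The claim is proved.

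\medskip
Fix a large $N$, and iterate the claim with $\kappa=2^{-j}\rho/8$, $j=1,2,\dots$. The changes of variables converge. For every small $\rho$ we get a holomorphic first integral $h=\delta+O(\delta^2)$ on $\{|\im x|<b/2,\ 2\rho/3<|\delta|<3\rho/2\}$. At real points it is the translation number of the orbit. So the integrals for different $\rho$ agree, and the singularity at $\delta=0$ is removable.

The vector field $V$ defined by $\iota_V\Omega=h^mdh$ is analytic and equals $\partial_x$ for $\delta=0$. It is tangent to the circles $h=\text{const}$ and commutes with $F$. Its time from the line $x=0$, normalized to have period $2\pi$, is the required $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tan}]
Analyticity of $\gamma$ was proved in Subsection 3.1. Apply Proposition \ref{pconj} to $T$. Reversal of segments conjugates $T$ to $T^{-1}$, so it acts as $(\theta,h)\mapsto(\theta+r(h),-h)$ with $r$ odd. Shifting $\theta$ by $r(h)/2$ we may assume $r=0$. Then $x=u(\theta,h)=\theta+O(h^2)$ is even in $h$, and $t=h/2+O(h^3)$ is odd. Let $P(\theta,h)$ be the common endpoint of the segments $(\theta\mp h/2,h)$. It is even in $h$ and satisfies (\ref{conj}). Moreover,
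\begin{equation}\label{pexp}
P(\theta,h)=\gamma(\theta)-\tfrac18h^2\gamma''(\theta)+O(h^2)\gamma'(\theta)+O(h^4).
\end{equation}
So $(\theta,h^2)$ are coordinates near $\gamma$.
\end{proof}

\section{Reconstruction of an orbit from its tails}

Everywhere in Sections 4 and 5 the billiard is integrable near the table. Set
$$P_j(\theta,h)=P(\theta+jh,h),\qquad Q_j=\tfrac12(P_{j-1}+P_j)=\gamma(x_j).$$
Here $x_j=\theta+(j-\frac12)h+O(h^2)$. So any given finite number of the differentials $dx_j$ are pairwise independent for small $h$. Cartesian coordinates are denoted by superscripts. The {\it differential field generated} by some vector functions is the field generated over $\cc$ by their coordinates and all the partial derivatives of these in $\theta$ and $h$.

\subsection{Algebraic dependence on the two ends}

\begin{lemma}\label{lalg}
For $i<j<l$ the coordinates of $P_j$ are algebraic over the differential field generated by $P_i$ and $P_l$.
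\end{lemma}

\begin{proof}
We may take $i=0$, $l=N\geq2$. Let $\mathcal E$ be the differential field generated by $P_0$ and $P_N$. Near $Q_j$ write $\gamma$ as the graph of a function $f_j$. Below its derivatives are evaluated at $Q_j^1$. Let $\mathcal L$ be the field generated over $\mathcal E$ by $P_j$ and $f_j^{(n)}$, $1\leq j\leq N$, $n\geq1$. Differentiating the tangency condition gives
\begin{equation}\label{transfer}
dQ_j^1=\frac{dP_{j-1}^2-f_j'\,dP_{j-1}^1}{f_j''\cdot(P_{j-1}^1-Q_j^1)},\qquad dP_j=-dP_{j-1}+2(1,f_j')\,dQ_j^1.
\end{equation}
So $\mathcal L$ is a differential field.

\medskip
{\bf Claim 1.} {\it The field extension $\mathcal L/\mathcal E$ is finitely generated.}

\medskip
The matrix $dP_N(dP_0)^{-1}$ has entries in $\mathcal E$. By (\ref{transfer}), it is a product of $N$ invertible matrices. The $j$-th of them is affine in $1/f_j''$ with a non-zero coefficient. So a generic linear combination $G\in\mathcal E$ of its entries, written as a function of the $P_j$, $f_j'$, $f_j''$, has $\partial G/\partial f_j''\neq0$ for every $j$. The $(N-1)$-th differential of $G$, as a binary form in $d\theta$, $dh$, equals
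$$\sum_{j=1}^N\frac{\partial G}{\partial f_j''}\,f_j^{(N+1)}(dQ_j^1)^{N-1}$$
plus terms involving only lower derivatives of the $f_j$. The $(N-1)$-th powers of $N$ pairwise independent linear forms are linearly independent. So each $f_j^{(N+1)}$ is a rational function over $\mathcal E$ of the $P_j$ and the lower derivatives. Differentiating these expressions proves the claim.

\medskip
Suppose that $\mathcal L/\mathcal E$ is not algebraic. Choose a transcendence basis $z=(z_1,\dots,z_d)$ among the generators. Near a generic real point with small $h>0$, all the generators, and also $\partial_\theta z$ and $\partial_hz$, are given by holomorphic functions of $(\theta,h,z)$ that are algebraic over $\mathcal E(z)$. Since $z$ is algebraically independent over $\mathcal E$, every algebraic identity between these functions and their derivatives that holds in $\mathcal L$ holds identically in $(\theta,h,z)$. In particular, the resulting system $dz=\Xi(\theta,h,z)$ satisfies the Frobenius condition.

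Change the initial value of $z_1$ by $\var$. We get an analytic family $P_j^\var$ with the same $P_0$ and $P_N$, satisfying the same differential relations. So each $Q_j^\var$ has rank one, and $P_j^\var$ is the outer billiard image of $P_{j-1}^\var$ in a germ of curve
$$\gamma_j^\var=\gamma+\Big(\sum_{n\geq1}\var^nw_{j,n}\Big)\gamma''.$$
The composition of these $N$ reflections does not depend on $\var$. The functions $w_{j,1}$ are not all zero, since $\partial z_1/\partial\var\neq0$.

\medskip
{\bf Claim 2.} {\it All the germs $w_{j,n}$ continue analytically to $\rr$.}

\medskip
Displacing a curve by $\var w\gamma''$ changes its outer billiard map, to first order, by the Hamiltonian field of $\pm2t\,w(x)$. So the coefficient at $\var^n$ of the composition gives an equation
$$d\Big(\sum_{j=1}^Nt_j\,w_{j,n}(x_j)\Big)=\Omega_n,$$
where $\Omega_n$ is built from the $w_{j,i}$ with $i<n$. By induction, $\Omega_n$ is analytic on $\rr\times(0,h_N)$, where $h_N$ is so small that the $dx_j$ are pairwise independent. Differentiate $N-2$ more times. As in Claim 1, we express each $w_{j,n}^{(N-1)}(x_j)$ as an affine function of the lower derivatives, with coefficients analytic on this whole region. Hence the lower derivatives satisfy a linear differential system, and they continue along every path in it. The continuation of $w_{j,n}(x_j)$ remains a function of $x_j$. The claim is proved.

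\medskip
Consequently the composition is independent of $\var$, as a formal series, on all of $\rr\times(0,h_N)$. Truncate the $\gamma_j^\var$ after $\var^N$. Fix $\theta$, put $\var=\eta h^2$, and use the affine coordinates $(\xi,\zeta)$ given by
$$\gamma(\theta)+h\xi\gamma'(\theta)+h^2\zeta\gamma''(\theta).$$
As $h\to0$, the $j$-th curve tends to the parabola $\zeta=\xi^2/2+\eta w_{j,1}(\theta)$, and $P_0$ tends to $(0,-\frac18)$, by (\ref{pexp}). The convergence is uniform for small complex $\eta$. The outer billiard about such a parabola preserves $\xi^2/2-\zeta$. On the level $\frac18$ it increases $\xi$ by $\sqrt{1+8\eta w_{j,1}(\theta)}$. Therefore
$$\sum_{j=1}^N\sqrt{1+8\eta w_{j,1}(\theta)}=N+O(\eta^{N+1}).$$
So the first $N$ power sums of the numbers $w_{j,1}(\theta)$ vanish, and all these numbers are zero. This contradiction proves the lemma.
\end{proof}

\subsection{Rational dependence on the tails}

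Let $\mck$ be the differential field generated by all the $P_j$. Let $\mck_m$ be the one generated by the $P_j$ with $|j|\geq m$.

\begin{proposition}\label{prat}
One has $\mck_m=\mck$ for every $m$.
\end{proposition}

\begin{proof}
By Lemma \ref{lalg}, $\mck$ is algebraic over each $\mck_m$. Let $\overline\mck$ be its algebraic closure. Let $\mathcal G$ be the group of automorphisms of $\overline\mck$ that fix some $\mck_m$ pointwise. They commute with $\partial_\theta$ and $\partial_h$, since derivations extend uniquely to algebraic extensions. It suffices to show that $\mathcal G$ fixes every $P_j$.

The substitutions $\theta\mapsto\theta+h$ and $h\mapsto-h$ act on $\mck$ by $P_j\mapsto P_{j+1}$ and $P_j\mapsto P_{-j}$ respectively. Any extensions of them to $\overline\mck$ normalize $\mathcal G$. Suppose that $\mu\in\mathcal G$ moves some $P_j$. After a shift, $\mu$ fixes $P_j$ for $j\leq0$, and $P_1'=\mu(P_1)\neq P_1$. Realize $P_1'$ as a meromorphic function of $(\theta,h^{1/n})$ near $(\theta_0,0)$, with $\theta_0$ a generic real number.

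\medskip
{\bf Claim.} {\it The function $P_1'$ is meromorphic in $(\theta,h^2)$.}

\medskip
The line $P_0P_1$ depends on $(\theta,h)$ with rank one, and it touches its envelope at $Q_1$. These are differential-algebraic relations. So they also hold for the line $\Lambda=P_0P_1'$ and the point $Q_1'=\mu(Q_1)$. For $h=0$ the line $\Lambda$ passes through $\gamma(\theta)$, so it is not constant there. Near the generic point $(\theta_0,0)$ it therefore takes values in a regular analytic family of lines $\Lambda(\vartheta)\ni\gamma(\vartheta)$.

If these are the tangent lines of $\gamma$, then $Q_1'$ is one of the two nearby tangency points $Q_0$, $Q_1$ seen from $P_0$. Both are impossible, because $Q_0=\mu(Q_0)$ and $P_1'\neq P_1$. So the lines $\Lambda(\vartheta)$ are transversal to $\gamma$, and they foliate a neighborhood of $\gamma(\theta_0)$. Hence $\Lambda$, $Q_1'$ and $P_1'$ are meromorphic functions of the point $P_0$. The claim is proved.

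\medskip
By the claim, the substitution $h\mapsto-h$ has an extension $J$ to $\overline\mck$ that fixes $P_1'$. Then
$$\lambda=\mu^{-1}J\mu J^{-1}\in\mathcal G,\qquad\lambda(P_{-1})=P_1.$$
Let $\lambda$ fix $\mck_m$. Its conjugate $\lambda_i$ by the $i$-th shift sends $P_{i-1}$ to $P_{i+1}$ and fixes $P_j$ for $|j-i|\geq m$. Apply successively $\lambda_{m+1},\lambda_{m+3},\dots$, and then $\lambda_{-m-1}^{-1},\lambda_{-m-3}^{-1},\dots$. For all integers $a,b\geq0$ we obtain an element of $\mathcal G$ acting by
\begin{equation}\label{move}
(P_{-m},P_0,P_m)\mapsto(P_{-m-2a},P_0,P_{m+2b}).
\end{equation}

The jet of $P_j$ of a given order at $(\theta,h)$ has the form $\mathcal J(\theta+jh,h;j)$. The function $\mathcal J$ is periodic in its first argument and polynomial in the last one. By Lemma \ref{lalg}, there is a polynomial relation
$$\mathcal R\big(P^1(\theta,h),\ \mathcal J(\theta-mh,h;-m),\ \mathcal J(\theta+mh,h;m)\big)=0$$
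with complex coefficients, which for generic $(\theta,h)$ is a non-trivial equation for $P^1$. By (\ref{move}), it remains true with $-m$ and $m$ replaced by $-m-2a$ and $m+2b$.

Fix a generic real $h$ with $h/\ell$ irrational. If a finite sum $\sum_ic_i(\theta+jh)j^i$ with continuous periodic $c_i$ vanishes for all $j=m+2b$, then all the $c_i$ vanish. Indeed, divide by the top power of $j$ and use density of $jh$ modulo $\ell$. Applying this in $b$ and in $a$ we get
$$\mathcal R\big(P^1(\theta,h),\ \mathcal J(\theta_-,h;-m),\ \mathcal J(\theta_+,h;m)\big)=0\quad\text{for all }\theta,\theta_-,\theta_+.$$
Fix $\theta_\pm$ for which the equation is non-trivial, and vary $\theta$. We get a non-zero polynomial with infinitely many roots. This contradiction proves the proposition.
\end{proof}

\section{Meromorphic continuation. Proof of Theorem \ref{tstrip}}

The map $P$ is holomorphic for $|\im\theta|<b$, $|h|<\rho_0$, with some $b,\rho_0>0$. Let $Y(h)\geq b$ be the width of its {\it meromorphic} continuation, as in (H2).

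\begin{lemma}\label{lwall}
Let $h_0\in(-\rho_0,\rho_0)$, let $h_0/\ell$ be irrational, and let $Y(h_0)<\infty$. Then $P$ does not extend meromorphically to a neighborhood of any point of the circle $Z=\{\im\theta=Y(h_0),\ h=h_0\}$.
\end{lemma}

\begin{proof}
Call a point of $Z$ {\it regular}, if $P$ extends meromorphically to a neighborhood of it. Suppose that regular points exist. Take any $(\theta_1,h_0)\in Z$. By density of the forward and backward orbits of the rotation, some $P_i$ with $i<0$ and some $P_l$ with $l>0$ are meromorphic in a bidisk centered at this point. By Lemma \ref{lalg}, each coordinate of $P$ satisfies a polynomial equation with coefficients holomorphic in this bidisk. We may take its leading coefficient and discriminant to be non-zero.

Let $\Gamma$ be the union of those components of their zero sets that differ from the line $h=h_0$. Near a point of $Z\setminus\Gamma$ the function $P$ can branch only around this line. A small loop around it can be moved into the region $\im\theta<Y(h_0)$, where $P$ is single-valued. A single-valued root of the equation is meromorphic, so the point is regular. The set $Z\cap\Gamma$ is discrete. By compactness, $Z$ has only finitely many non-regular points.

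The points $\theta_1+jh_0$ are distinct modulo $\ell$. So there is an $m$ such that every $P_j$ with $|j|\geq m$ is meromorphic near $(\theta_1,h_0)$. By Proposition \ref{prat}, $P_0$ is a rational function of finitely many of them and of their derivatives. So $(\theta_1,h_0)$ is regular. Thus all of $Z$ is regular, contrary to the definition of $Y(h_0)$.
\end{proof}

\begin{lemma}\label{lpath}
Let $\gamma$ continue holomorphically along a closed vertical segment $I$ going up from the real axis. Then $P$ continues holomorphically to a neighborhood of $I\times\{0\}$.
\end{lemma}

\begin{proof}
It suffices to continue the tangency parameter $u(\theta,h)=\theta+O(h^2)$, since $P$ is expressed through it by (\ref{t01}). Let $\gamma$ be holomorphic in the $4r$-neighborhood of $I$. Let $u$ be already continued to $B\times\{|h|<2\rho\}$, where $B$ is a small disk centered at $\theta_0\in I$. We continue it up to $\theta_0+ir$, decreasing $\rho$ if necessary.

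By (\ref{form}), an orbit starting in $B$ can be followed for $O(r/|h|)$ steps in both directions, with $\delta=h+O(h^3)$ and $x=\theta+O(h^2)$. This continues $u$ to all $(\theta,h)$ such that $|\theta-\theta_0|<3r$, $\rho/2<|h|<2\rho$, and $\theta+h\zz$ meets $B$. The result does not depend on the starting point, since $B$ is convex.

Use the coordinates $(s,\lambda)$ given by
$$\theta=\theta_0+is(1-\lambda^2),\qquad h=\rho\lambda.$$
For $s\in[0,r]$ and $\lambda=e^{i\phi}$ one has $\theta-\theta_0=2s\lambda\sin\phi\in h\rr$. So $u$ is defined near $[0,r]\times\{|\lambda|=1\}$. For $s$ near $0$ it is defined for all $|\lambda|\leq1$. By (H1), it continues to a neighborhood of $[0,r]\times\{\lambda=0\}$. Finitely many such steps cover $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tstrip}]
Let $H$ be the half-width of the maximal strip in which $\gamma$ is meromorphic. Suppose that $\gamma$ extends across a boundary point; by reality we may take it on the upper line. Then $\gamma$ continues holomorphically along some vertical segment that avoids its poles and has height $y>H$. By Lemma \ref{lpath}, so does $P$, for $|h|<\rho$. By Lemma \ref{lwall}, $Y(h)\geq y$ for all $h\in(-\rho,\rho)$ outside a countable set.

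The function $Y$ is positive and superharmonic. The minimum principle in the two half-disks gives $Y(h)\geq y-C|h|$. The mean value inequality on small circles then gives $Y(0)\geq y$. So $\gamma=P(\cdot,0)$ is meromorphic for $|\im x|<y$. This contradicts the definition of $H$.
\end{proof}

\section{Complex dynamics near infinity. Proof of Theorem \ref{main}}

Let the billiard be integrable at both ends. We use the notation of Subsection 2.2 and the strip $\mcs$ from Theorem \ref{tstrip}. Let $\{|\im\sigma|<H'\}$ be the maximal strip in which $K$ is holomorphic. Set $d(\sigma)=H'-|\im\sigma|\in(0,\infty]$.

\subsection{An a priori bound}

\begin{lemma}\label{lzero}
The function $K$ has no zeros in the strip $|\im\sigma|<H'$. The function $x(\sigma)=\int K^{2/3}d\sigma$ maps this strip to $\mcs$, and $g=\gamma\circ x$ there.
\end{lemma}

\begin{proof}
Continue $x(\sigma)$ from the real axis along any path avoiding the zeros of $K$. If it reached $\partial\mcs$, then $g\circ x^{-1}$ would extend $\gamma$ across a boundary point. So it stays in $\mcs$, and $g=\gamma\circ x$.

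Suppose that $K$ has a zero $\sigma_0$ of order $n\geq1$. Near it
$$x(\sigma)-x_0\sim\text{const}\cdot(\sigma-\sigma_0)^{1+2n/3}.$$
The continuations around $\sigma_0$ cover a punctured neighborhood of $x_0$. So $x_0\in\mcs$. Since $\gamma$ is meromorphic at $x_0$, its tangent direction is a holomorphic map to $\mathbb{CP}^1$ near $x_0$. Hence the direction of $e(\sigma)$ differs from that of $e(\sigma_0)$ by $O(|\sigma-\sigma_0|^{1+2n/3})$. This contradicts $[e,e']=1$.
\end{proof}

\begin{lemma}\label{lbound}
One has $|K(\sigma)|\leq C(1+d(\sigma)^{-3/2})$.
\end{lemma}

\begin{proof}
We have to show that $\min(1,d)|x'|$ is bounded. Suppose that it is not. Take $H_n\uparrow H'$, and let $\sigma_n$ maximize $\min(1,H_n-|\im\sigma|)|x'(\sigma)|$ on $|\im\sigma|\leq H_n$. Set
$$\lambda_n=x'(\sigma_n),\qquad r_n=\tfrac12\min(1,H_n-|\im\sigma_n|).$$
Then $r_n|\lambda_n|\to\infty$. One has $|x'|\leq2|\lambda_n|$ on the disks of radius $r_n$ centered at $\sigma_n$ and at $\sigma_n+\omega$. By Liouville's theorem, the functions $x(\sigma_n+\zeta/\lambda_n)-x(\sigma_n)$ converge to $\zeta$ locally uniformly on $\cc$. So there are $\zeta_n\to\ell$ such that the points $\sigma_n'=\sigma_n+\zeta_n/\lambda_n$ satisfy $x(\sigma_n')=x(\sigma_n)+\ell$.

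The map $\gamma$ is single-valued and $\ell$-periodic on $\mcs$. So the tangent vectors $e(\sigma_n)$ and $e(\sigma_n')$ are parallel. On the other hand, $|K+K^*|\leq C|\lambda_n|^{3/2}$ on the first disk, and (\ref{ode}) gives
$$[e(\sigma_n),e(\sigma_n')]=\frac{\zeta_n}{\lambda_n}\big(1+O(|\lambda_n|^{-1/2})\big)\neq0.$$
This contradiction proves the lemma.
\end{proof}

\subsection{Crossing the boundary of the strip}

Integrability near infinity is used only in the next lemma.

\begin{lemma}\label{lent}
One has $H'=\infty$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{pconj} to $T^2$ near infinity. We get analytic coordinates, again denoted by $(\theta,h)$, in which $T^2$ is the translation by $2h$ and
$$\sigma=\theta+u_1(\theta)h+O(h^2),\qquad\delta=h+a(\theta)h^2+O(h^3).$$
The second component of (\ref{form}) gives $a'=0$, and the first one gives $u_1'=a$. So $a=0$ by periodicity, and after a shift of $\theta$
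\begin{equation}\label{init}
\sigma(\theta,h)=\theta+O(h^2),\qquad\delta(\theta,h)=h+O(h^3).
\end{equation}
The map $T$ preserves the real circles $h=\text{const}$ and commutes with $T^2$. So it is the translation by $\omega+h$. Define $\widetilde P$ by
\begin{equation}\label{ptil}
\widetilde P(\theta+\tfrac h2,h)=h\Big(g(\sigma)-\frac{e(\sigma)}\delta\Big),\qquad
\widetilde P(\theta+\omega-\tfrac h2,h)=h\Big(g(\sigma)+\frac{e(\sigma)}\delta\Big),
\end{equation}
where $\sigma=\sigma(\theta,h)$, $\delta=\delta(\theta,h)$. The two formulas agree, because each segment starts where the previous one ends. The map $\widetilde P$ is holomorphic near $\rr\times\{0\}$. Let $\widetilde Y(h)>0$ be the width of its {\it holomorphic} continuation, as in (H2).

Suppose that $H'<\infty$. Then $|K|\leq Cd^{-3/2}$, by Lemma \ref{lbound}. The function $\Delta=H'-\widetilde Y$ is subharmonic or identically $-\infty$, and $\Delta\leq H'$. Write $h=\rho e^{i\phi}$ and $\nu=|\sin\phi|$, with $\rho$ small.

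\medskip
{\bf Claim 1.} {\it For $\nu>0$ the functions $\sigma$ and $\delta$ continue holomorphically to the region $\im\theta\geq0$, $d(\theta)>C_1(\rho+(\rho/\nu)^{4/3})$. There, with $d=d(\theta)$,}
\begin{equation}\label{orb}
|\delta/h-1|\leq C\rho^2\nu^{-1}d^{-3/2},\qquad|\sigma-\theta|\leq C\rho^2\nu^{-2}d^{-1/2}.
\end{equation}

Start near the real axis, where (\ref{init}) holds. Iterate $T^2$ forward if $\im h>0$, and backward if $\im h<0$. Each iteration decreases $d(\theta)$ by $2\rho\nu$. As long as $|\sigma-\theta|\leq d/4$ and $|\delta/h-1|\leq\frac12$, Proposition \ref{pstep} applies on disks of radius $d/2$ with $M=Cd^{-3/2}$. So one iteration changes $\delta/h$ by $O(\rho^3d^{-5/2})$. Summation gives the first inequality in (\ref{orb}). Then one iteration changes $\sigma-\theta$ by $O(\rho^3\nu^{-1}d^{-3/2})$, and summation gives the second one. For large $C_1$ these inequalities imply the two provisional assumptions, with room to spare for the next iteration. The claim follows by induction.

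\medskip
{\bf Claim 2.} {\it One has $\Delta(h)\leq C|h|$ for small $h\neq0$.}

\medskip
By Claim 1 and (\ref{ptil}), $\Delta\leq C\min(1,\rho+(\rho/\nu)^{4/3})$. The mean of the right-hand side over $\phi$ is $O(\rho)$. Apply the Poisson inequality on the circle of radius $2|h|$. This proves the claim.

\medskip
{\bf Claim 3.} {\it Fix $\var>0$. If $\rho$ is small enough and $\nu\geq\var$, then $\Delta(h)\leq\var\rho-\frac12\rho\nu$.}

\medskip
By Claim 1, for $d(\theta)\geq2C_1\rho$ one has $\sigma-\theta=O(\rho^{3/2})$ and $\delta/h-1=O(\rho^{1/2})$, with constants depending on $\var$. A bounded number of further steps reaches every $\theta$ with $d(\theta)>\var\rho$. The segments $[\sigma_0,\sigma_1]$ of these steps have length $O(\rho)$ and lie in the region $d\geq\var\rho/2$, where $\rho^2|K|=O(\rho^{1/2})$. So (\ref{d01}) reads
$$\delta_i=(\sigma_1-\sigma_0)(1+O(\rho^{1/2})),\qquad i=0,1.$$
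By Rouch\'e's theorem, these steps are holomorphic and preserve the form of both estimates. Thus $\sigma$ and $\delta/h$ are holomorphic for $0\leq\im\theta<H'-\var\rho$, with $d(\sigma)>0$ and $\delta\neq0$. Now use the first formula (\ref{ptil}) if $\im h>0$, and the second one if $\im h<0$. In both cases $\widetilde P$ continues by $\frac12|\im h|$ farther than $\sigma$ and $\delta$. The claim is proved.

\medskip
Average $\Delta$ over the circle $|h|=\rho$, using Claim 3 for $\nu\geq\var$ and Claim 2 for $\nu<\var$. For small $\var$ we get
$$\Delta(0)\leq(C\var-1/\pi)\rho<0.$$
So $\widetilde P$ is holomorphic near $\{0\leq\im\theta\leq H'\}\times\{0\}$. By (\ref{init}) and (\ref{ptil}),
$$e(\theta)=-\widetilde P(\theta,0),\qquad
2g(\theta)=\frac{\partial}{\partial h}\Big|_{h=0}\Big(\widetilde P(\theta+\tfrac h2,h)+\widetilde P(\theta+\omega-\tfrac h2,h)\Big).$$
Hence $K=[g',e']$ continues holomorphically across the line $\im\sigma=H'$, and by reality across the line $\im\sigma=-H'$. This contradicts the definition of $H'$.
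\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $K$ is entire by Lemma \ref{lent}, and bounded by Lemma \ref{lbound}. So it is a positive constant. By (\ref{ode}), $e''=-2Ke$ and $g'=Ke$. Therefore
$$g(\sigma)=g_0+g_1\cos(\sqrt{2K}\,\sigma)+g_2\sin(\sqrt{2K}\,\sigma)$$
with constant vectors $g_0$, $g_1$, $g_2$. Thus $\gamma$ is an ellipse.
\end{proof}

\end{document}
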